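\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1.15in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hck}{\mathrm{Hck}}
\newcommand{\Par}{\mathrm{Par}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\WD}{\mathrm{WD}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\cInd}{\mathrm{cInd}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\colim}{\mathop{\mathrm{colim}}}
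\newcommand{\bZ}{\mathbf Z}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bA}{\mathbf A}
\newcommand{\Zl}{\overline{\mathbb Z}_\ell}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\sO}{\mathscr O}
\newcommand{\fs}{\mathfrak s}

\begin{document}

\title{Sheaves on $\Bun_G$ with $\overline{\mathbb Z}[1/p]$-coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any reductive group over a non-archimedean local field of residue characteristic $p$. We prove that the categories of $\Zl$-sheaves on $\Bun_G$, for all primes $\ell\neq p$, are base changes of a single $\overline{\mathbb Z}[1/p]$-linear category, compatibly with gluing functors, Hecke operators and geometric Eisenstein series. As applications, we show that the integral cohomology of every local Shimura variety is independent of $\ell$ in each degree, and is torsion-free for almost all $\ell$.
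\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Prologue}
The categorical local Langlands conjecture of Fargues and Scholze \cite{FS} compares sheaves on $\Bun_G$ with coherent sheaves on a stack of $L$-parameters. The second category has a model over $\mathbb Z[1/p]$ \cite{DHKM2}. The first is glued from categories of smooth representations, which also make sense over $\mathbb Z[1/p]$. The gluing, however, is governed by $\ell$-adic cohomology, so it is defined one prime at a time.

Scholze \cite{Sch} constructed a motivic version of the first category, and deduced that semisimple $L$-parameters are independent of $\ell$. His category is linear over motives over $\overline{\mathbb F}_p$. To pass from motives to a ring of algebraic numbers, one would like a cohomology theory over $\overline{\mathbb F}_p$ which specializes to all the $\ell$-adic ones. No such theory is known. Its existence would imply that the Betti numbers of an arbitrary variety are independent of $\ell$ and that torsion occurs at only finitely many $\ell$. In this paper we use the geometric Eisenstein series of Hamann, Hansen and Scholze \cite{HHS} to show that $\Bun_G$ is rigid enough to do without such a theory.

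\subsection{Main results}
Let $E$ be a non-archimedean local field with residue field $\mathbb F_q$ of characteristic $p$, and let $G/E$ be a connected reductive group. Put $\bZ=\overline{\mathbb Z}[1/p]$ and $\bQ=\overline{\mathbb Q}$. We write $\cW$ for the $\bZ$-linear form of the category of Weil--Deligne representations constructed in \cite{Sch}; see \S\ref{ss:recollections}.

\begin{theorem}[\S\ref{ss:gluing}]\label{thm:main}
There is a compactly generated $\bZ$-linear stable $\infty$-category $D(\Bun_G,\bZ)$ with the following structures.
\begin{enumerate}
\item A semiorthogonal decomposition into the derived categories of smooth representations $D(G_b(E),\bZ)$, $b\in B(G)$, with functors $i_{b\sharp}\dashv i_b^*\dashv i_{b*}$ and $i_{b!}\dashv i_b^!$.
\item Hecke operators $T_V:D(\Bun_G,\bZ)\to D(\Bun_G,\bZ)\otimes\cW^{\otimes I}$ for $V\in\mathrm{Rep}_{\bZ}({}^LG^I)$, monoidal in $V$ and functorial in the finite set $I$.
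\item For every prime $\ell\neq p$ and every embedding $\iota:\bQ\to\Ql$, an equivalence
\[D(\Bun_G,\bZ)\otimes_{\bZ,\iota}\Zl\cong D(\Bun_G,\Zl)\]
compatible with (1) and (2).
\end{enumerate}
These data can be chosen for all Levi subgroups containing a fixed minimal one, in such a way that the functors $\Eis_{P!}$ and $\CT_{P*}$ are also defined over $\bZ$.
\end{theorem}

There is no hypothesis on $G$, $p$ or $\ell$. The same category therefore also recovers $D(\Bun_G,\overline{\mathbb F}_\ell)$ for every $\ell\neq p$.

Here is an outline of the proof. By a structure theorem for tensor categories, adelic cohomology over $\overline{\mathbb F}_q$ is one member of a family of cohomology theories. The family is parametrized by a stack $\mathrm{Spec}(\sO)/\cG$, where $\cG$ is a connected proreductive group and $\sO^{\cG}=\bQ$. This stack has a closed point $o$, which corresponds to numerical equivalence. Write $\cR$ for its derived category. Motivic sheaves give an $\cR$-linear category $D(\Bun_G,\cR)$, and the essential result is that this family of categories is constant.

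\begin{theorem}[Lemma \ref{lem:good}, Theorem \ref{thm:constant}]\label{thm:introconstant}
There is a full $\bQ$-linear subcategory $\cD^\chi\subset D(\Bun_G,\cR)$ with $\cD^\chi\otimes_{\bQ}\cR\cong D(\Bun_G,\cR)$, which is compatible with the stratification, Hecke operators and Eisenstein series.
\end{theorem}

Theorem \ref{thm:main} follows by gluing $\cD^\chi$ to the $\ell$-adic categories over the adeles. Because of the action of $\cG$, constancy is a \emph{property} of an object of $\cR$, and this property is closed under extensions. So we can prove Theorem \ref{thm:introconstant} by excision, without ever computing a differential.

We treat Eisenstein series and cuspidal sheaves separately. For Eisenstein series, a leading term argument with large Hecke operators moves any non-constant $\Hom$ complex far away from the semistable locus. There the gluing between strata is computed by Zastava spaces, and hence by Hecke operators for Levi subgroups.

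The cuspidal case is more delicate. It is conjectured in \cite{HHS,Ta} that cuspidal sheaves have irreducible $L$-parameters. We need a statement of this kind over $\cR$, and we prove the following one.

\begin{theorem}[Theorem \ref{thm:discrete}]
Let $G$ be quasisplit. The perfect complex $R\Gamma(\WD,\widehat{\mathfrak g}_{\mathrm{ad}})$ on the stack of $L$-parameters acts by zero on the cuspidal part of $D(\Bun_G,\cR)$. In other words, the cuspidal part is supported on discrete parameters.
\end{theorem}

The proof rests on a commutation relation for a Chern class on the Hecke stack. To exploit this relation we also need a weak form of Artin vanishing for moduli of local shtukas (Theorem \ref{thm:artin}).

\subsection{Some applications}
Let $(G,b,\mu)$ be a local shtuka datum. For $K\subset G(E)$ compact open, let $R\Gamma_c(\Sht_K,\Lambda)$ be the compactly supported cohomology of the moduli space of shtukas of level $K$, with coefficients in the Satake sheaf attached to $\mu$ \cite[\S IX.3]{FS}. For minuscule $\mu$ this is, up to shift and twist, the cohomology of the local Shimura variety. In particular all Rapoport--Zink towers are included.

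\begin{theorem}[\S\ref{ss:shtukas}]\label{thm:shtukas}
\begin{enumerate}
\item There is a complex $\mathcal K$ of smooth $\bZ$-representations of $G(E)\times G_b(E)$, with an action of the Weil--Deligne group of the reflex field, such that
\[\mathcal K\otimes_{\bZ,\iota}\Zl\cong\colim_K R\Gamma_c(\Sht_K,\Zl)\]
equivariantly, for all $\ell\neq p$ and all $\iota$. In particular, the cohomology group in degree $i$ is the base change of the single module $H^i(\mathcal K)$.
\item For each $K$, the groups $H^i_c(\Sht_K,\mathbb Z_\ell)$ are torsion-free for all but finitely many $\ell$.
\item Let $K$ be pro-$p$, and let $\rho$ be an admissible complex of $\bZ$-representations of $G_b(E)$. For all but finitely many $\ell$, the complex $R\Hom_{G_b(E)}(R\Gamma_c(\Sht_K,\Lambda),\rho\otimes_{\bZ,\iota}\Lambda)$ has the same Betti numbers for $\Lambda=\overline{\mathbb F}_\ell$ as for $\Lambda=\Ql$. These numbers do not depend on $\ell$ or $\iota$.
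\end{enumerate}
\end{theorem}

\subsection{Earlier work and further questions}
The closest earlier result is Scholze's theorem on $L$-parameters \cite{Sch}, and his formalism is used throughout. For general rigid spaces, independence of $\ell$ is known for alternating sums of traces \cite{Mi,Wu}. Boyer \cite{Boy} proved that the cohomology of the Lubin--Tate tower is torsion-free. Theorem \ref{thm:shtukas}.(2) is an analogue of Gabber's theorem for smooth projective varieties \cite{Ga}, which is one of our inputs.

Several of the ideas below have precedents. The family of cohomology theories comes from work of Andr\'e--Kahn and O'Sullivan \cite{AK,OS}, and the use of Frobenius weights to prove formality goes back to Deligne; see \cite{CH}. Commutation relations for Chern classes on Hecke stacks of algebraic curves are studied in \cite{FYZ,Liu,WW}. The principle that such classes rigidify the spectral action is suggested by Beraldo's work \cite{Bera}, and the trace identity which we extract from them is reminiscent of \cite{HKW}. Theorem \ref{thm:artin} is a cohomological substitute for the expected Stein property of local Shimura varieties \cite{Ha,Ya}. We combine it with a tensor power argument in the manner of Bhatt--Mathew \cite{BM}.

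We do not prove that $D(\Bun_G,\bZ)$ is independent of the choices made in its construction. The finite set of primes in Theorem \ref{thm:shtukas}.(2) is not effective, and our argument allows it to depend on $K$. It would be interesting to bound it uniformly in the tower.

\subsection*{Notation}
Let $k=\overline{\mathbb F}_q$, and let $\varpi$ be a uniformizer of $E$. We write $\Gamma$ for the absolute Galois group of $E$ and $\WD$ for its Weil--Deligne group. We fix $\sqrt q\in\bZ$ and a generator $\zeta$ of $\prod_{\ell\neq p}\mathbb Z_\ell(1)(k)$. The letter $E'$ denotes a finite Galois extension of $E$ splitting the group under discussion, and $L$-groups are formed with $\mathrm{Gal}(E'/E)$. Put
\[\widehat\bZ=\prod_{\ell\neq p}(\mathbb Z_\ell\otimes\overline{\mathbb Z}),\qquad \bA=\widehat\bZ\otimes\mathbb Q.\]
Each $\iota$ extends to a map $\widehat\bZ\to\Zl$.

We follow the sign conventions of \cite{HHS}, so that the slopes of the bundle attached to $b$ are given by $-\nu_b$. The \emph{slope} of a connected component of $\Bun_M$ is the Newton point of its basic element. We write $\nu^+$ for the dominant conjugate of $\nu$, and $2\rho_P$ for the sum of the roots of the unipotent radical $U_P$. We abbreviate $\Eis_{P!}$ to $\Eis_P$. Hecke operators are indexed so that $T_V$ adds $\omega$ to the Kottwitz invariant when $Z(\widehat G)$ acts on $V$ by $\omega$.

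\section{Coefficients}

\subsection{Motivic sheaves on $\Bun_G$}\label{ss:recollections}
Let $\DM=D_{\mathrm{mot}}(k)$ be the category of \'etale motives over $k$. By \cite{Sch}, its mixed Tate subcategory is the derived category of a stack over $\mathbb Z[1/p]$ with generic fiber $B\mathbb G_m$, and $\zeta$ defines a $\mathbb Z[1/p]$-point of this stack.

A \emph{coefficient category} is a $\bZ$-linear presentably symmetric monoidal stable $\infty$-category $\cR$, with a colimit-preserving symmetric monoidal functor $\DM\to\cR$ whose restriction to mixed Tate motives is identified with the fiber at $\zeta$. We put $D(X,\cR)=D_{\mathrm{mot}}(X)\otimes_{\DM}\cR$. The operations $\otimes$, $f^*$ and $f_!$ commute with change of $\cR$, and excision holds. For the $\ell$-adic realization $\cR=D(\Zl)$, this recovers the category $D(\Bun_G,\Zl)$ of \cite{FS,HHS}.

We use the following results of \cite{Sch}, which are the motivic versions of results of \cite{FS}.

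\begin{enumerate}
\item[(A)] We have $D(\Bun_G^b,\cR)=D(G_b(E),\bZ)\otimes\cR$. The functor $i_b^*$ has a left adjoint $i_{b\sharp}$, defined by the chart $\mathcal M_b\to\Bun_G$. A sheaf on $\Bun_G$ is compact if and only if it has finite support and compact stalks.

\item[(B)] The diamond $\Div^1$ is proper and smooth. There is a $\bZ$-linear category $\cW$ with $D(Y\times(\Div^1)^I,\cR)=D(Y,\cR)\otimes\cW^{\otimes I}$ for $Y=\ast$ and $Y=\Bun_G$. The category $\cW\otimes\bQ$ is the derived category of representations of $\WD$, and with rational coefficients the pushforward along $\Div^1$ is $R\Gamma(\WD,-)$.

\item[(C)] Geometric Satake gives ULA sheaves $\cS_V$ on the local Hecke stacks, compatibly with fusion and constant terms. Over $E'$, the extension by zero of the constant sheaf on a Schubert cell lies in the thick subcategory generated by twists of the $\cS_V$. One obtains Hecke operators $T_V$. For $\bQ$-linear $\cR$ these give a spectral action, denoted $*$, of perfect complexes on the stack $\Par_G$ of Weil--Deligne parameters, as in \cite[Chapter X]{FS}.
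\end{enumerate}
We also write $T_V$ for the endofunctor obtained by forgetting the Weil--Deligne action. It is defined for every representation $V$ of $\widehat G$, and $T_{V^\vee}$ is both its left and right adjoint.

Let $P,P^-$ be opposite parabolics with Levi $M$. We need the following facts from \cite[\S2.2, Theorem 3.1.2, Theorem 3.2.1]{HHS}; see also \cite{Ta}.

\begin{enumerate}
\item[(D1)] The functors $\Eis_P$ are transitive and preserve compact objects. The right adjoint of $\Eis_P$ is $\CT_{P*}\cong\CT_{P^-!}$.

\item[(D2)] Suppose $b\in B(M)$ and $\nu_b$ is positive on the roots of $U_P$. Up to a shift and an unramified twist, we have $\Eis_{P^-}i^M_{b!}\cong i_{b!}$ and $i_b^{M*}\CT_{P^-!}\cong i_b^*$. If $b$ is moreover basic in $M$, then likewise $\Eis_Pi^M_{b!}\cong i_{b\sharp}$, and there is a map $\Eis_Pi^M_{b!}\to\Eis_{P^-}i^M_{b!}$ which is an isomorphism at $b$.

\item[(D3)] If $b\in B(M)$ is basic in $G$, then $\Eis_Pi^M_{b!}$ is parabolic induction followed by $i_{b!}$.
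\end{enumerate}
These are stated in \cite{HHS} for $\mathbb Z_\ell[\sqrt q]$-algebras. Their proofs use only (A), excision, Bernstein--Zelevinsky duality, the smoothness and dualizing complexes of $\Bun_G$ and of Banach--Colmez spaces, and classical second adjointness. All of these are available motivically \cite[\S\S2--3]{Sch}, so the same proofs apply to any $\cR$. We will not need Drinfeld's compactification. Finally, since a $P$-bundle degenerates to its associated $M$-bundle, we have:
\begin{enumerate}
\item[(D4)] Every point in the support of $\Eis_Pi^M_{b!}(-)$ has Newton point $\leq\nu_b^+$.
\end{enumerate}

\subsection{A family of realizations}
For $X/k$ smooth and projective, $H^i(X,\mathbb Z_\ell)$ has rank independent of $\ell$ \cite{Del} and is torsion-free for almost all $\ell$ \cite{Ga}. After inverting some integer, any given compact motive lies in the thick subcategory generated by Tate twists of such $X$. Hence the product of the $\ell$-adic realizations of a compact motive is a perfect complex over $\prod_{\ell\ne p}\mathbb Z_\ell$. This makes $D(\widehat\bZ)$ and $D(\bA)$ into coefficient categories.

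\begin{proposition}\label{prop:family}
There exist
\begin{itemize}
\item a connected group $\cG$ over $\bQ$ which is a countable inverse limit of reductive groups,
\item a commutative $\bQ$-algebra $\sO$ with an action of $\cG$, such that $\sO^{\cG}=\bQ$,
\item an invariant homomorphism $o:\sO\to\bQ$ and a homomorphism $a:\sO\to\bA$,
\end{itemize}
and a structure of coefficient category on the derived category $\cR$ of $\cG$-equivariant $\sO$-modules, such that $a^*:\cR\to D(\bA)$ is a map of coefficient categories.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to Chow motives.} A compact rational motive descends to some finite field, so its $\bA$-realization has a Frobenius. By \cite{Del}, this Frobenius is killed by a rational polynomial whose roots are Weil numbers. The decomposition according to the weights of these roots is compatible with tensor products and with enlarging the finite field. So the realization lifts to a symmetric monoidal functor to graded complexes of $\bA$-modules.

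The lifted functor sends a Chow motive to a sum of projective modules, with weight $i$ placed in degree $i$. Such objects form an ordinary category. Thus on Chow motives the realization is the classical tensor functor $X\mapsto\bigoplus_iH^i(X,\bA)[-i]$. Exact symmetric monoidal functors on compact rational motives correspond to additive symmetric monoidal functors on the heart of the Chow weight structure \cite{Bon,Ao}. It is therefore enough to factor this classical functor through $\cR$.

\emph{Step 2: the structure theorem.} Take Chow motives with $\bQ$-coefficients modulo the kernel of $H^*(-,\bA)$, and let $\mathcal A$ be the idempotent completion. By \cite{KM} the K\"unneth projectors exist in $\mathcal A$, so $\mathcal A$ is graded. We change its symmetry by the Koszul sign. Then $\mathcal A$ is rigid, $\End(1)=\bQ$, and every object has a vanishing exterior power.

By \cite{AK,OS}, any such category is equivalent to the category of equivariant modules $\tilde\sO\otimes\sigma$, where $\sigma$ runs over the finite-dimensional representations of a proreductive group $\tilde\cG$, and $\tilde\sO$ is a commutative $\tilde\cG$-algebra with $\tilde\sO^{\tilde\cG}=\bQ$ and an invariant $\bQ$-point $o$. Since $\mathcal A$ is countable, $\tilde\cG$ is the limit of a sequence of surjections of algebraic groups. Placing the degree $i$ part of a motive in cohomological degree $i$ gives a tensor functor from Chow motives to complexes of equivariant $\tilde\sO$-modules.

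\emph{Step 3: the adelic point.} Every smooth surjective affine $\bA$-scheme has a section. Indeed, it descends to $\widehat\bZ[1/n]$ for some $n$, which is a product of rings $\mathbb Z_\ell\otimes\overline{\mathbb Z}$ and $\mathbb Q_\ell\otimes\bQ$. Over each factor there is a section, because finitely many prescribed extensions of local fields can be absorbed by one extension of number fields. These sections assemble because the scheme is affine.

By induction along the tower, every $\tilde\cG$-torsor over $\bA$ is trivial. So the restriction of $H^*(-,\bA)$ to $\mathrm{Rep}(\tilde\cG)$ is the forgetful functor. This means that $H^*(-,\bA)$ is the fiber at a point $a:\tilde\sO\to\bA$.

\emph{Step 4: shrinking the group.} Put $\sO=\tilde\sO_{\mathrm{red}}$. Both $o$ and $a$ factor through $\sO$. Let $\cG$ be the identity component of the kernel of the Tate character. The grading defines a central cocharacter $w$ of $\tilde\cG$, which acts trivially on $\sO$ and has weight $\pm2$ on the Tate character. Thus $\tilde\cG$ acts on $\sO^{\cG}$ through a profinite group, with invariants $\bQ$. If $f\in\sO^{\cG}$ vanishes at $o$, then the elementary symmetric functions of its finitely many conjugates vanish. So $f$ is nilpotent, hence zero. This proves $\sO^{\cG}=\bQ$.

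The Tate object becomes trivial in $\cR$. By Step 3 every unit of $\bA$ is a square. So we can use $w$ to adjust the trivialization of the torsor until the two trivializations of the Tate object over $\bA$ agree.
\end{proof}

From now on $\cR$ denotes this category. We put $\cD_G=D(\Bun_G,\cR)$, and write $\uHom$ for the $\cR$-valued $\Hom$. Pulling back along $\sO\to\bA\to\Ql$ gives the \emph{$\ell$-adic fibers}. Pulling back along $o$ gives the \emph{special fiber}, which retains an action of $\cG$.

\subsection{Constant objects}
Since $\cG$ is proreductive and $\sO^{\cG}=\bQ$, the functor $D(\bQ)\to\cR$ is fully faithful. We call the objects in its image \emph{constant}. They are closed under shifts, extensions, retracts and colimits. For a character $\chi$ of $\cG$, we write $Y\langle\chi\rangle$ for the twist of $Y$ by $\chi$.

Let $D(G(E))$ be the derived category of smooth $\bQ$-representations. We likewise view it as the full subcategory of constant objects in $D(G(E))\otimes\cR$. The next lemma includes the case $G=1$.

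\begin{lemma}\label{lem:nakayama}
Let $Y\in D(G(E))\otimes\cR$ be compact. If $o^*Y=0$, then $Y=0$. If $\cG$ acts trivially on $o^*Y$, then $Y$ is constant.
\end{lemma}

\begin{proof}
Let $\mathfrak m=\ker o$, and let $N$ be a finitely generated equivariant $\sO$-linear smooth representation with $N=\mathfrak mN$. For $K$ compact open, $N^K$ is finite over $\sO\otimes\mathfrak Z$, where $\mathfrak Z$ is the Bernstein center. Its annihilator $I$ is $\cG$-stable, and $1\in I+\mathfrak m\otimes\mathfrak Z$. Taking invariants gives $1\in I$, so $N=0$. Hence $Y$ and $o^*Y$ have the same top cohomological degree $n$. This proves the first claim.

If $\cG$ acts trivially on $o^*Y$, then $H^n(Y)^{\cG}\to H^n(o^*Y)$ is surjective. So there is a finitely generated projective representation $\Pi$ and a map $\Pi[-n]\to Y$ whose cone has special fiber in degrees $<n$. The cone then lies in degrees $<n$ and satisfies the same hypothesis. Iterating, we write $Y$ as a colimit of constant objects.
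\end{proof}

For a Bernstein component $\fs$ we write $D_\fs\subset D(G(E))$ for the corresponding summand, and $\Pi_\fs$ for a finitely generated projective generator. An \emph{unramified twist} is the tensor product with an unramified representation of $G^{\mathrm{ab}}(E)$, of any dimension.

\begin{lemma}\label{lem:block}
Let $\fs$ be supercuspidal.
\begin{enumerate}
\item If a localizing subcategory of $D_\fs$ is stable under unramified twists and contains a nonzero compact object, then it equals $D_\fs$.
\item Let $\cC\subset D_\fs\otimes\cR$ be a localizing subcategory which is stable under unramified twists and contains a nonzero compact object. Suppose that $\uHom(Y,Y')$ is constant for all $Y,Y'\in\cC$ with $Y$ compact. Then $\cC=D_\fs\langle\chi\rangle$ for a unique $\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{BD}, $D_\fs$ is the derived category of an Azumaya algebra on a smooth affine variety, and unramified characters permute the closed points of this variety transitively. Let $\pi$ be irreducible. A nonzero compact object supported at the point $\pi$ generates the same thick subcategory as $\pi$, and any two such objects have nonzero $R\Hom$. The universal unramified twist of $\pi$ generates $D_\fs$. Starting from any nonzero compact object, cones of central endomorphisms produce a nonzero one supported at a single point. This proves (1).

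In (2), the same procedure and Lemma \ref{lem:nakayama} give a compact $Y\in\cC$ such that $o^*Y$ is nonzero and supported at one point. Write $o^*Y=\bigoplus_\sigma Y_\sigma\otimes\sigma$, with $\sigma$ running over irreducible representations of $\cG$. As $\uHom(Y,Y)$ is constant, $\cG$ acts trivially on $\sigma^\vee\otimes\sigma'$ whenever $Y_\sigma$ and $Y_{\sigma'}$ are nonzero. So only one $\sigma$ occurs, and it is a character $\chi$. By Lemma \ref{lem:nakayama} we have $Y\in D_\fs\langle\chi\rangle$, and by (1) we get $D_\fs\langle\chi\rangle\subset\cC$. For the reverse inclusion, apply the hypothesis to $\Pi_\fs\langle\chi\rangle$.
\end{proof}

\section{Normalizations and first results}

\subsection{Good normalizations}
A \emph{block} of $\Bun_G$ is a Bernstein component $\fs$ of $G_b(E)$ for some $b\in B(G)$. The $\fs$-part of a sheaf is the corresponding summand of its stalk at $b$.

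\begin{definition}
A \emph{normalization} is a function $\chi$ from blocks to $X^*(\cG)$. We let $\cD_G^\chi\subset\cD_G$ be the full subcategory of sheaves whose $\fs$-part lies in $D_\fs\langle\chi(\fs)\rangle$ for every $\fs$. We say that $\chi$ is \emph{good} if $\cD^\chi_G$ contains $i_{b\sharp}\Pi_\fs\langle\chi(\fs)\rangle$ for every $\fs$.
\end{definition}

\begin{lemma}\label{lem:good}
Let $\chi$ be good. Then $\cD_G^\chi\otimes_{\bQ}\cR\to\cD_G$ is an equivalence. A sheaf $F$ lies in $\cD_G^\chi$ if and only if $\uHom(Y,F)$ is constant for all compact $Y\in\cD_G^\chi$.
\end{lemma}

\begin{proof}
Put $Y_\fs=i_{b\sharp}\Pi_\fs\langle\chi(\fs)\rangle$. By adjunction, $F\in\cD^\chi_G$ if and only if all $\uHom(Y_\fs,F)$ are constant, and $F=0$ if and only if they all vanish. So the $Y_\fs$ are compact generators of $\cD_G^\chi$, they generate $\cD_G$ over $\cR$, and the $\uHom$ between them are constant. Both claims follow.
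\end{proof}

The following theorem is the precise form of Theorem \ref{thm:introconstant}. Its proof is completed in \S\ref{ss:center}.

\begin{theorem}\label{thm:constant}
Let $M$ run over the Levi subgroups of $G$ containing a fixed minimal one. There are good normalizations $\chi$ for all $M$ such that the categories $\cD_M^\chi$ are preserved by Hecke operators and by Eisenstein functors.
\end{theorem}

Until \S\ref{ss:center} we assume that $G$ is quasisplit. We fix a Borel subgroup and a maximal torus $T$ in it, and all Levi subgroups are assumed to contain $T$.

\subsection{Cuspidal blocks}
A smooth representation of $G^{\mathrm{ab}}(E)$ defines a sheaf on $\Bun_{G^{\mathrm{ab}}}$, and hence on $\Bun_G$. Tensoring with such a sheaf commutes with $\Eis_P$ and with the endofunctors $T_V$, by the projection formula.

The next lemma is the elementary part of the compatibility between Hecke operators and Eisenstein series. Compare \cite{BG} and the results announced in \cite[\S1.4]{HHS}.

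\begin{lemma}\label{lem:filtration}
Let $V=\bigoplus_\omega V_\omega$ be the decomposition of a representation of $\widehat G$ under $Z(\widehat M)$. Then $T_V\Eis_P(A)$ has a finite filtration whose graded pieces are, up to shift, the sheaves $\Eis_P(T_{V_\omega}A)$.
\end{lemma}

\begin{proof}
We work over $\Div^1_{E'}$. By base change, $T_V\Eis_P(A)$ is a $!$-pushforward from $\Bun_P\times_{\Bun_G}\Hck_G$. This stack is stratified by the open and closed pieces $\Hck_P^\omega$ of the Hecke stack of $P$ \cite[Proposition VI.3.1]{FS}, and finitely many of them meet the support of $\cS_V$. Consider the map $\Hck_P^\omega\to\Hck_M^\omega\times_{\Bun_M}\Bun_P$ which remembers the second $P$-bundle. It is a twisted form of $\Gr_P^\omega\to\Gr_M^\omega$. By (C), it carries $\cS_V$ to $\cS_{V_\omega}$ up to shift and twist. The normalizing factor in $\Eis_P$ is a shifted unramified twist, so the lemma follows by excision.
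\end{proof}

\begin{definition}
A block $\fs$ at a basic point is \emph{cuspidal} if the $\fs$-part of $\Eis_P(A)$ vanishes for all proper $P$ and all $A\in\cD_M$. We let $\cD_G^{\mathrm{cusp}}$ be the sum of the categories $i_{b!}(D_\fs\otimes\cR)$ over the cuspidal blocks.
\end{definition}

\begin{lemma}\label{lem:cusp}
Cuspidal blocks are supercuspidal. The category $\cD_G^{\mathrm{cusp}}$ is left and right orthogonal to all Eisenstein series from proper parabolics, and it is stable under Hecke operators.
\end{lemma}

\begin{proof}
Left orthogonality holds by definition. Let $\cD^\perp$ be the right orthogonal of the Eisenstein series. By (D2) and (D3), its objects have vanishing $*$- and $!$-stalks at non-basic points, and supercuspidal stalks at basic points. A block is cuspidal exactly when $i_{b*}(D_\fs\otimes\cR)\subset\cD^\perp$. In that case it is supercuspidal and $i_{b!}=i_{b*}$ on it. So $\cD_G^{\mathrm{cusp}}\subset\cD^\perp$.

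By Lemma \ref{lem:filtration}, $\cD^\perp$ is stable under Hecke operators. It remains to show that if a block $\fs$ contains a nonzero compact object $Y$ of $\cD^\perp$, then $\fs$ is cuspidal. Let $F$ be the $\fs$-part of a compact Eisenstein series. Then $\uHom(F\otimes\psi,Y)=0$ for all unramified characters $\psi$. So every translate of the support of $o^*F$ misses the support of $o^*Y$, which is nonempty by Lemma \ref{lem:nakayama}. Hence $o^*F=0$, and $F=0$.
\end{proof}

\section{A vanishing theorem}

This section concerns only $\ell$-adic sheaves, for one prime $\ell\neq p$.

\subsection{Affinoid towers}
The formal models in the following proof are those used by Scholze for the Hodge--Tate period map \cite[Lemma II.1.1]{SchTor}.

\begin{lemma}\label{lem:tower}
Let $F$ be a complete algebraically closed non-archimedean field of characteristic $p$. Let $(X_i)$ be a cofiltered system of quasicompact separated smooth rigid spaces over $F$ of dimension $d$, with finite surjective transition maps. Suppose that $X=\lim X_i^{\mathrm{perf}}$ is affinoid perfectoid. Then $X_i$ is affinoid for large $i$, and $H^j(X,\mathbb F_\ell)=0$ for $j>d$.
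\end{lemma}

\begin{proof}
Let $t\in F$ be a pseudouniformizer, and write $X=\mathrm{Spa}(R,R^+)$. We add to the system all inverse Frobenius twists of the $X_i$. Then, on the preimage in $X$ of an affinoid open, the functions from finite level are dense.

Choose $f_0,\dots,f_n\in R^+$ generating the unit ideal of $R$, such that each $U_j=\{|f_k|\leq|f_j|\text{ for all }k\}$ maps into an affinoid open at finite level. For large $i$, the set $U_j$ is the preimage of an affinoid open $U_{j,i}\subset X_i$, and there are $f_{kj}\in\mathcal O^+(U_{j,i})$ with $|f_{kj}-f_k|\leq|tf_j|$ on $U_j$. The formal schemes $\mathrm{Spf}\,\mathcal O^+(U_{j,i})$ glue, along the loci where $f_{kj}/f_{jj}$ is invertible, to a formal model $\mathfrak X_i$. The transition maps between these models are finite. The $f_{jj}$ generate an open invertible ideal $\mathcal I$. Modulo $t$, the $f_k$ define a map to $\mathbb P^n$ under which $\mathcal O(1)$ pulls back to $\mathcal I$.

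The ring $\mathcal O^+(U_j)/t=\colim_i\mathcal O^+(U_{j,i})/t$ is integral over the image of $R^+[f_0/f_j,\dots,f_n/f_j]$. Apply this to finitely many generators at one level. Since the transition maps are finite, we find $g_1,\dots,g_r\in R^+$ such that
\[(f,g):\mathfrak X_i/t\to\mathbb P^n\times\mathbb A^r\]
is defined and finite for all large $i$.

By Serre vanishing and $t$-adic completeness, $H^{>0}(\mathfrak X_i,\mathcal I^m)=0$ for large $m$. So $H^1(\mathfrak X_i,\mathcal O)$ is killed by a power of $t$. Passing to inverse Frobenius twists shows that $\colim_iH^1(\mathfrak X_i,\mathcal O)$ is killed by $t$. Hence, for every $g\in R^+$ and every $s$, the class of $tg$ modulo $t^s$ lifts to some $\mathcal O(\mathfrak X_i)$. Therefore $\bigcup_i\mathcal O(X_i)$ is dense in $R$.

We may now assume that the $f_k$ and $g_l$ lie in $\mathcal O^+(X_i)$, and that $\sum h_kf_k=1$ with $h_k\in\mathcal O(X_i)$. The functions $(f,g,h)$ map $X_i$ to the affinoid $B$ cut out in a polydisc by this equation. The rational subsets defined by the $f_k$ cover $B$. Their preimages are the $U_{j,i}$, which are finite over them by the finiteness of $(f,g)$ modulo $t$. So $X_i$ is finite over $B$, and is affinoid. The last claim follows from Artin vanishing for smooth affinoids \cite{Berk}; see also \cite[Theorem 7.3]{BM}.
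\end{proof}

\subsection{Moduli of shtukas}
The point of the following theorem is that the bound does not depend on $V$.

\begin{theorem}\label{thm:artin}
Let $H/E$ be semisimple, and let $\pi,\pi'$ be irreducible supercuspidal $\Ql$-representations of $H(E)$. For every representation $V$ of $\widehat H$, the complex $R\Hom_{H(E)}(i_1^*T_Vi_{1!}\pi,\pi')$ lies in degrees $\leq2$.
\end{theorem}

We work over $\mathrm{Spd}\,C$, where $C$ is the completed algebraic closure of $E$. Let $x$ be the resulting point of the Fargues--Fontaine curve, with local equation $\xi$. A \emph{$p$-cover} of a spatial diamond is a finite composite of torsors under pro-$p$ groups. It is a limit of finite \'etale covers, and pullback along it is injective on the cohomology of $\mathbb F_\ell$-sheaves. A $p$-cover of an affinoid perfectoid space is affinoid perfectoid.

\begin{lemma}\label{lem:balls}
The diamond $B_{\mathrm{dR}}^+/\xi^m$ is an increasing union of quasicompact opens, each of which has a $p$-cover by the perfectoid closed ball of dimension $m$ over $C^\flat$.
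\end{lemma}

\begin{proof}
Let $\mathbb B_m=W_{\mathcal O_E}(\mathcal O^+)/\xi^m$. It is an iterated extension of closed unit discs $\mathbb B_1$, so it is a quasicompact open in $B_{\mathrm{dR}}^+/\xi^m$. The opens $\varpi^{-r}\mathbb B_m$ exhaust.

Let $\mathbb D$ be the perfectoid disc $|u-1|\leq|\varpi^\flat|$. The map $\mathbb D\to\mathbb B_1$ given by $(u^\sharp-1)/\varpi$ is a $\mathbb Z_p(1)$-torsor in mixed characteristic, and an isomorphism in equal characteristic. As $\mathbb D$ is affinoid perfectoid, this map lifts to a map $s:\mathbb D\to\mathbb B_m$. Then $(u,z)\mapsto s(u)+\xi z$ is a $p$-cover $\mathbb D\times\mathbb B_{m-1}\to\mathbb B_m$, and we conclude by induction.
\end{proof}

Let $Y$ be the sheaf of automorphisms of the trivial $H$-bundle away from $x$ which are meromorphic at $x$. It is an $H(E)$-torsor over an open subset of $\Gr_H$.

\begin{proposition}\label{prop:artin}
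Let $\mathcal F$ be a mod $\ell$ Satake sheaf on $\Gr_H$. Then $R\Gamma(Y,\mathcal F)$ lies in degrees $\leq2$.
\end{proposition}

\begin{proof}
\emph{Step 1: an exhaustion.} Embed $H$ in $\mathrm{SL}_N$. For large $m$, the pullback of $\mathcal F$ is supported on the locus $Y_m$ of matrices with poles of order at most $m$. This is a closed subspace of the Banach--Colmez space $H^0(\mathcal O(mx))^{N^2}$, which is an $E^{N^2}$-torsor over $(\xi^{-m}B_{\mathrm{dR}}^+/B_{\mathrm{dR}}^+)^{N^2}$. Over a quasicompact open, this torsor reduces to a compact open subgroup, so it is a disjoint union of $p$-covers.

On an affinoid perfectoid space, the vanishing locus of a section of $B_{\mathrm{dR}}^+/\xi^r$ is Zariski closed, and hence affinoid perfectoid. This follows by induction on $r$, using that Zariski closed immersions are compatible with tilting \cite[\S5]{SchDia}. The equations of $H$ are conditions of this kind, since $H^0(\mathcal O(m'x))$ embeds in $\xi^{-m'}B^+_{\mathrm{dR}}/\xi B^+_{\mathrm{dR}}$.

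By Lemma \ref{lem:balls}, $Y_m$ is therefore an increasing union of opens, each of which is a disjoint union of quasicompact opens $Y'$ having an affinoid perfectoid $p$-cover $\tilde Y$. Allowing one degree for $R^1\!\lim$, it suffices to show that $R\Gamma(\tilde Y,\mathcal F)$ lies in degrees $\leq1$. Note that $Y'$ is stable under an open pro-$p$ subgroup $K_1\subset H(E)$. So $\tilde Y$ is a $p$-cover of $Y'/K_1$, which is quasicompact, separated and \'etale over a finite union of Schubert varieties.

\emph{Step 2: d\'evissage.} The sheaf $\mathcal F$ is perverse and $L^+H$-equivariant. It is thus an iterated extension of sheaves $j_{O!}\mathbb F_\ell[n]$, where $O$ is an Iwahori orbit and $n\geq d:=\dim O$. It suffices to show that $R\Gamma(\tilde Y,j_{O!}\mathbb F_\ell)$ lies in degrees $\leq d+1$.

The preimage of $O$ in $\tilde Y$ is Zariski locally closed. Indeed, let $z$ be a point of the base alcove. For a representation $U$ of $H_C$, the condition that $g$ carries the standard lattice into a given step of the Moy--Prasad filtration at $z$ is Zariski closed and Iwahori-invariant. On the orbit of $\xi^\nu$, these conditions determine the minimum of $\langle\lambda,\nu-z\rangle$ over the weights $\lambda$ of $U$. As $U$ varies they determine the Weyl orbit of $\nu-z$, and hence $\nu$.

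So the preimage of $O$ is a union of subsets $\{f\neq0\}$ of a Zariski closed $Z\subset\tilde Y$. The extension by zero from a union has a left resolution by extensions by zero from the finite intersections. We are reduced to bounding $R\Gamma(Z,j_!\mathbb F_\ell)$, where $j$ is the inclusion of one such subset $\{f\neq0\}$. By continuity and Mayer--Vietoris, this complex is
\[\colim_{\epsilon\to0}\ \mathrm{fib}\big(R\Gamma(\{|f|\geq\epsilon\},\mathbb F_\ell)\to R\Gamma(\{|f|=\epsilon\},\mathbb F_\ell)\big).\]

\emph{Step 3: comparison with rigid spaces.} Let $Z'$ be one of these two rational subsets of $Z$. It is a quasicompact open in $\tilde Y\times_{\Gr_H}O$. Root group coordinates identify $O$ with a product of diamonds $B_{\mathrm{dR}}^+/\xi^{n_\alpha}$, where $\sum n_\alpha=d$. So $Z'$ maps into a quasicompact open $O'\subset O$ which has a $p$-cover by $\mathbb D^d$.

The space $Z'\times_{O'}\mathbb D^d$ is a $p$-cover of $Z'$, so it is affinoid perfectoid. It is also a quasicompact open in a $p$-cover of $(Y'/K_1)\times_{\Gr_H}\mathbb D^d$. It is therefore a limit, along finite \'etale covers, of quasicompact separated \'etale spaces over $\mathbb D^d$. These are perfections of smooth rigid spaces of dimension $d$ over $C^\flat$. By Lemma \ref{lem:tower}, $Z'$ has no cohomology above degree $d$. This gives the bound required in Step 2.
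\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:artin}]
Choose a $\mathbb Z_\ell$-form of $V$, and an open pro-$p$ subgroup $K$ with $\pi^K\ne0$ and $\pi'^K\neq0$. Let $Q=i_1^*T_Vi_{1!}\cInd_K^{H(E)}\mathbb Z_\ell$. This is a compact object, and its reduction modulo $\ell$ is $R\Gamma_c(Y/K,\cS)$ for a Satake sheaf $\cS$. The complex $R\Hom(Q,\mathbb Z_\ell)$ is derived $\ell$-complete. Its reduction is $R\Gamma(Y/K,\mathbb D\cS)$, where $\mathbb D\cS$ is the Verdier dual, and this is a summand of $R\Gamma(Y,\mathbb D\cS)$. So $R\Hom(Q,\mathbb Z_\ell)$ lies in degrees $\leq2$. The same is true of its summand
\[R\Hom(Q^K,\mathbb Z_\ell)=R\Hom_{H(E)}(Q,\mathrm{Ind}_K^{H(E)}\mathbb Z_\ell).\]
Supercuspidal representations of $H(E)$ are projective and injective. Thus $\pi$ is a summand of $\cInd_K^{H(E)}\Ql$, and $\pi'$ is a summand of $(\mathrm{Ind}_K^{H(E)}\mathbb Z_\ell)\otimes\Ql$. Since $Q$ is compact, we conclude by tensoring with $\Ql$.
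\end{proof}

\section{Cuspidal sheaves}

\subsection{The Casimir relation}
We return to coefficients in $\cR$. Let $\tau$ be the sheaf on $\Div^1$ given by the cyclotomic character in degree $-2$. For $S\to\Div^1$, a vector bundle on the corresponding divisor in $X_S$ has Chern classes in $H^0(S,\tau^{\otimes i})$, by the projective bundle formula.

Write $x,y$ for the two legs over $(\Div^1)^2$, and $\Delta$ for the diagonal. The line bundle $\mathcal O(x)|_y$ is trivialized off $\Delta$, so it has a localized Chern class
\[\delta:\Delta_*1\to\tau_y.\]
For fixed $x$, this is the class of a closed point of the Fargues--Fontaine curve, which is nonzero. So $\delta$ identifies the invertible sheaf $\Delta^!\tau_y$ with $1$. It thereby identifies $\tau$ with the dualizing sheaf of $\Div^1$, and becomes the fundamental class of the diagonal.

If $\cS$ is ULA over $(\Div^1)^2$, then $\delta$ gives $\Delta^*\cS\cong\Delta^!(\cS\otimes\tau_y)$. For an endomorphism $\Omega$ of $\Delta^*\cS$, we write $\delta\Omega$ for the resulting map $\cS\to\cS\otimes\tau_y$.

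Let $H/E$ be semisimple. For cocharacters of a maximal torus, put $(\lambda,\mu)=\sum_\alpha\langle\alpha,\lambda\rangle\langle\alpha,\mu\rangle$, where the sum is over all roots.

We define a class $c$ on the local Hecke stack with one leg $y$. Introduce a second point $z$, and consider modifications $\mathcal E\dashrightarrow\mathcal E'$ at $y$ of bundles on the formal neighborhood of $y+z$. The bundles $\mathcal E|_z$ and $\mathcal E'|_z$ are identified off the locus $z=y$. Hence
\[\mathrm{ch}_2(\mathrm{ad}\,\mathcal E'|_z)-\mathrm{ch}_2(\mathrm{ad}\,\mathcal E|_z)\]
is canonically a class with supports in that locus. After trivializing $\mathcal E$, the locus is a section of the smooth map $\Gr_{H,y}\times\Div^1_z\to\Gr_{H,y}$. By purity, the class is $\delta$ times a unique class $c$ on the local Hecke stack, with coefficients in $\tau_y$.

Suppose that $H$ is split and that the modification comes from a modification of type $\mu$ of Borel bundles. Let $\mathcal E^\alpha$ be the line bundle attached to the root $\alpha$. Expanding $\mathrm{ch}_2=\frac12\sum_\alpha c_1(\mathcal E^\alpha)^2$ gives
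\begin{equation}\label{eq:c}
c=\sum_\alpha\langle\alpha,\mu\rangle\,c_1(\mathcal E^\alpha|_y)+\tfrac12(\mu,\mu)\,c_1(\mathcal O(y)|_y).
\end{equation}

Let $V,W$ be representations of ${}^LH$, placed at $x$ and $y$. The fusion product $\cS_{V\boxtimes W}$ is a pushforward from each of the two convolution stacks, according to the order of the modifications. On either stack we may multiply by the class $c$ of the modification at $y$. This gives two maps
\[c',c'':\cS_{V\boxtimes W}\to\cS_{V\boxtimes W}\otimes\tau_y,\]
where $c'$ corresponds to modifying first at $y$.

\begin{proposition}\label{prop:casimir}
We have $c''-c'=\delta\Omega$ for an endomorphism $\Omega$ of the ${}^LH$-representation $V\otimes W$. For all weights $\lambda,\mu$, the component of $\Omega$ in $\End(V_\lambda\otimes W_\mu)$ is the scalar $(\lambda,\mu)$.
\end{proposition}

\begin{proof}
Off the diagonal, the two convolution stacks are identified compatibly with the modification at $y$. So $c''-c'$ lifts canonically to a map into
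\[\Delta_*\Delta^!(\cS_{V\boxtimes W}\otimes\tau_y)=\Delta_*\cS_{V\otimes W}.\]
By geometric Satake, this is an endomorphism $\Omega$ of $V\otimes W$.

The construction is \'etale local near the diagonal, so to compute $\Omega$ we may assume that $H$ is split. Apply the constant term functor for a Borel. It sends $\cS_{V\boxtimes W}$ to the direct sum, over $(\lambda,\mu)$, of the constant sheaves $V_\lambda\otimes W_\mu$ on the locus of torus modifications of type $\lambda x+\mu y$.

Each convolution stack induces a filtration of this sum, by the type of the intermediate Borel bundle, with the summands as graded pieces. Multiplication by $c$ preserves this filtration, and acts on the graded pieces by \eqref{eq:c}. For $c'$ we evaluate \eqref{eq:c} at $\mathcal E$, and for $c''$ we evaluate it at $\mathcal E(\lambda x)$. The diagonal entries of $c''-c'$ are thus $(\lambda,\mu)\delta$. Since $\delta\neq0$, the claim follows.
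\end{proof}

\subsection{Discreteness}
Let $\mathbb T$ be the perfect complex $R\Gamma(\WD,\widehat{\mathfrak g}_{\mathrm{ad}})$ on $\Par_G$. Thus $\mathbb T*F=R\Gamma(\WD,T_{\widehat{\mathfrak g}_{\mathrm{ad}}}F)$. We use the same notation for other groups.

\begin{proposition}\label{prop:discrete}
Let $H/E$ be semisimple and simply connected. Let $\Sigma$ be a set of irreducible supercuspidal $\bQ$-representations of $H(E)$ such that $\bigoplus_{\pi\in\Sigma}i_{1!}\pi\otimes\cR$ is stable under Hecke operators. Then $\mathbb T*i_{1!}\pi=0$ for all $\pi\in\Sigma$.
\end{proposition}

\begin{proof}
We drop $i_{1!}$ from the notation, and write
\[T_V\pi=\bigoplus_{\pi'}\pi'\boxtimes M_V(\pi',\pi).\]
The sum is finite. The sheaf $M_V(\pi',\pi)$ on $\Div^1$ is dualizable, with dual $M_{V^\vee}(\pi,\pi')$. On $(\Div^1)^2$ we have two decompositions
\[\bigoplus_{\pi'}M_V(\pi'',\pi')\boxtimes M_W(\pi',\pi)\cong M_{V\boxtimes W}(\pi'',\pi)\cong\bigoplus_{\pi'}M_V(\pi',\pi)\boxtimes M_W(\pi'',\pi').\]
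The class $c$ defines a natural transformation $T_W\to T_W\otimes\tau$, which is linear over sheaves on the other copy of $\Div^1$. Consequently:
\begin{itemize}
\item[$(\ast)$] The map $c'$ is a sum of maps of the form $\mathrm{id}\boxtimes(-)$ in the first decomposition, and $c''$ is such a sum in the second.
\end{itemize}
Steps 1 and 2 take place in one $\ell$-adic fiber, and Step 3 takes place in the special fiber.

\emph{Step 1: concentration.} By Theorem \ref{thm:artin} and duality, all $M_V(\pi',\pi)$ lie in degrees $[-2,2]$. Suppose that $M_V(\pi',\pi)$ has cohomology in degree $i$, and $M_W(\pi',\pi)$ in degree $j$. Then $M_{(W^\vee\otimes V)^{\otimes n}}(\pi,\pi)$ has cohomology in degree $n(i-j)$ for every $n$, so $i=j$. Thus $M_V(\pi',\pi)$ is concentrated in a single degree, which does not depend on $V$. This degree is $0$ when $\pi'=\pi$.

\emph{Step 2: $\ell$-adic vanishing.} Consider direct sums of exterior products of finite-dimensional representations of $\WD$. Every map between such objects is a sum of exterior products of maps. So the K\"unneth bigrading on $H^2(\WD\times\WD,-)$ is functorial on them.

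Take $V=W=\widehat{\mathfrak h}$. The sheaf of endomorphisms of $T_{V\boxtimes W}\pi$ is $M_{\End V\boxtimes\End W}(\pi,\pi)$. By Step 1 it is a sum of the above kind. We regard $c'$, $c''$ and $\delta\Omega$ as classes in $H^2$ of its cyclotomic twist. By $(\ast)$, both $c'$ and $c''$ have bidegree $(0,2)$. So the $(1,1)$-component of $\delta\Omega$ vanishes.

Project along the maps $\End V\to\widehat{\mathfrak h}^\vee$ and $\End W\to\widehat{\mathfrak h}^\vee$ dual to the action. The image of $\Omega$ is the invariant form $\beta(X,Y)=\tr(\Omega\cdot(X\otimes Y))$. By Proposition \ref{prop:casimir}, its restriction to the Cartan subalgebra is
\[\sum_{\lambda,\mu}(\lambda,\mu)\lambda(X)\mu(Y),\]
where $\lambda,\mu$ run over the roots of $\widehat H$. This is positive definite on rational points, so $\beta$ is nondegenerate. Hence the components of $\beta$ are perfect copairings between $M_{\widehat{\mathfrak h}^\vee}(\pi,\pi')$ and $M_{\widehat{\mathfrak h}^\vee}(\pi',\pi)$. The components of $\delta\beta$ are then the copairings of Poincar\'e duality on $\Div^1$.

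Since their $(1,1)$-parts vanish, we get $H^1(\WD,M_{\widehat{\mathfrak h}^\vee}(\pi,\pi'))=0$ for all $\pi,\pi'$. Weil--Deligne cohomology lives in degrees $0,1,2$ and has Euler characteristic zero, so it vanishes entirely. As $\widehat{\mathfrak h}^\vee\cong\widehat{\mathfrak h}$, this says that $\mathbb T*\pi$ vanishes in the $\ell$-adic fiber.

\emph{Step 3: a trace identity.} Let $g\in\cG(\bQ)$, and let $t_g(V)$ be the matrix with entries $\tr(g\mid o^*M_V(\pi',\pi))$. Then $t_g$ is an action of the representation ring of $\widehat H$ on the vector space with basis $\Sigma$.

Compose the relation $c''-c'=\delta\Omega$ with $g$, and take the trace on the dualizable sheaf $o^*M_{V\boxtimes W}(\pi',\pi)$. By $(\ast)$, we find that $\tr(g\Omega)\,\delta$ is pulled back from the second copy of $\Div^1$. But $\delta$ has a nonzero $(1,1)$-component, because $H^1(\WD,\bQ)\neq0$. Hence $\tr(g\Omega)=0$.

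Decomposing $V\otimes W$ into generalized eigenspaces of $\Omega$, we see that $t_g$ kills the class function $s\mapsto\tr(s\Omega\mid V\otimes W)$. Let $f_V,f_W$ be the characters of $V,W$. By Proposition \ref{prop:casimir}, the restriction of this class function to the maximal torus $\widehat T_H$ is $(df_V,df_W)$.

The characters $f_V$ span the ring $\mathsf K$ of functions on $\widehat T_H$ invariant under the finite group generated by the Weyl group and $\Gamma$. Let $J\subset\mathsf K$ be the ideal generated by all $(df,df')$. At a point $s$, the covectors $df(s)$ span the invariants of the stabilizer of $s$. This subspace is rational, so it is isotropic only if it is zero. It is zero for only finitely many $s$. Thus $\mathsf K/J$ is finite-dimensional, and $t_g(J)=0$ for all $g$.

\emph{Step 4: passage to $\cR$.} The ring of functions on $\Par_H$ acts on $\pi$ through a maximal ideal, since $\End(\pi)=\bQ$. Let $\Par^h$ be the base change of $\Par_H$ to the henselization at this ideal. Perfect complexes on $\Par^h$ act on the thick subcategory generated by the Hecke translates of $\pi$, and $t_g$ extends to them.

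Let $\Phi$ be a Frobenius element, and let $\widehat{\mathfrak h}^I$ be the bundle of inertia invariants. By Hensel's lemma, $\widehat{\mathfrak h}^I$ and $\widehat{\mathfrak h}^I(-1)$ have direct summands $\mathcal V_0$ and $\mathcal V_1$ on which $\Phi-1$ is nilpotent modulo the maximal ideal, and off which it is invertible. Then $\mathbb T$ is the fiber of $\Phi-1$ on the complex
\[\mathcal V=[\mathcal V_0\xrightarrow{N}\mathcal V_1],\]
where $N$ is the monodromy operator. The endomorphism $\Phi-1$ is nilpotent on $\mathcal V*\pi$. So by Step 2, $\mathcal V*\pi$ vanishes in the $\ell$-adic fiber.

All tensor powers and exterior powers of $N$ therefore act invertibly on $\pi$ in that fiber. A line bundle cannot act by zero, so $\mathcal V_0$ and $\mathcal V_1$ have the same rank $r$. Put $\mathcal L=\det\mathcal V_1\otimes\det\mathcal V_0^\vee$. The map
\[\det N:\pi\to\mathcal L*\pi\]
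is an isomorphism in the $\ell$-adic fiber.

Since $\mathcal L$ is invertible, $\uHom(\mathcal L*\pi,\mathcal L*\pi)$ is the unit of $\cR$. So the special fiber of $\mathcal L*\pi$ is a shift of a single member of $\Sigma$, with $\cG$ acting through a character $\chi$. By Lemma \ref{lem:nakayama} and the $\ell$-adic isomorphism, $\mathcal L*\pi\cong\pi\langle\chi\rangle$. In particular $\chi(g)$ is an eigenvalue of $t_g(\mathcal L)$.

The line bundle $\mathcal L$ is a summand of $U=\bigwedge^r\widehat{\mathfrak h}\otimes\bigwedge^r\widehat{\mathfrak h}^\vee$. Its class thus satisfies the monic equation
\[\sum_i(-1)^i\,[\textstyle\bigwedge^iU]\,[\mathcal L]^{\dim U-i}=0\]
over $\mathsf K$. By Step 3, $t_g(\mathcal L)$ satisfies a nonzero polynomial over $\bQ$ which does not depend on $g$. So $\chi$ takes finitely many values. As $\cG$ is connected, $\chi$ is trivial.

Therefore $\det N$ acts on $\pi$ by an element of $\sO^{\cG}=\bQ$. This element is nonzero in the $\ell$-adic fiber, so it is invertible. On the other hand, $\det N:\mathcal V\to\mathcal V\otimes\mathcal L$ is null-homotopic by Cramer's rule. Hence $\mathcal V*\pi=0$, and $\mathbb T*\pi=0$.
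\end{proof}

\begin{theorem}\label{thm:discrete}
We have $\mathbb T*F=0$ for every $F\in\cD_G^{\mathrm{cusp}}$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:cusp}, $\mathbb T*F$ is supported at basic points. Let $b$ be basic, let $H$ be the simply connected cover of the derived group of $G_b$, and consider $f:\Bun_H\to\Bun_{G_b}\cong\Bun_G$. The Grassmannian of $H$ is the neutral component of that of $G$. So by base change, $f^*$ commutes with the Hecke operators attached to representations of $\widehat H=\widehat G_{\mathrm{ad}}$.

Let $\Sigma$ be the set of irreducible constituents of restrictions to $H(E)$ of representations in the cuspidal blocks at $b$. These constituents are supercuspidal, hence direct summands. So $\Sigma$ satisfies the hypothesis of Proposition \ref{prop:discrete}, by Lemma \ref{lem:cusp}. Thus $f^*(\mathbb T*F)=\mathbb T*f^*F=0$, and $\mathbb T*F$ vanishes at $b$.
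\end{proof}

\subsection{Normalizing the cuspidal blocks}
Let $\mathfrak S$ be the set of cuspidal blocks of $\Bun_M$, for all Levi subgroups $M\subseteq G$. The relative Weyl group of $G$ acts on $\mathfrak S$, and so does the group of smooth characters of $G^{\mathrm{ab}}(E)$. Let $\mathsf W$ be the product of these two groups. Every element of $\mathsf W$ has a power which acts trivially, since every smooth character has an unramified power.

\begin{proposition}\label{prop:cuspnormal}
There is a $\mathsf W$-invariant function $\chi:\mathfrak S\to X^*(\cG)$ such that, for each $M$, the category
\[\cC_M=\bigoplus_{\fs\text{ cuspidal}}i_{b!}D_\fs\langle\chi(\fs)\rangle\subset\cD_M\]
is stable under Hecke operators.
\end{proposition}

\begin{proof}
Fix $M$ and cuspidal blocks $\fs,\fs'$ of $\Bun_M$. On the special fiber, the component of $T_V$ from $\fs$ to $\fs'$ has the form $\bigoplus_\sigma\sigma\otimes T_{V,\sigma}$. Here $\sigma$ runs over the irreducible representations of $\cG$, and $T_{V,\sigma}:D_\fs\to D_{\fs'}$ preserves colimits and compact objects and commutes with unramified twists. By Lemma \ref{lem:block}.(1), either $T_{V,\sigma}=0$ or it kills no nonzero compact object.

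Let $\Xi(\fs',\fs)$ be the set of $\sigma$ such that $T_{V,\sigma}\neq0$ for some $V$. By adjunction, $\Xi(\fs,\fs')$ consists of the duals of the members of $\Xi(\fs',\fs)$. By composition, if $\sigma\in\Xi(\fs',\fs)$ and $\sigma'\in\Xi(\fs'',\fs')$, then all constituents of $\sigma'\otimes\sigma$ lie in $\Xi(\fs'',\fs)$.

We claim that $\Xi(\fs,\fs)$ is finite. Only representations $V$ of $\widehat M/Z(\widehat M)^\Gamma$ matter, since the others change the connected component. The compact object $F=i_{b!}\Pi_\fs$ is supported on finitely many components of $\Par_M$. Let $[U/\widehat M]$ be the open locus in these components where $\mathbb T$ is acyclic. By Theorem \ref{thm:discrete}, the functor $-*F$ factors through restriction to $[U/\widehat M]$.

The group $\widehat M/Z(\widehat M)^\Gamma$ acts on the quasi-affine scheme $U$ with finite stabilizers, because $H^0(\mathbb T)$ vanishes at each point. So the derived category of the quotient stack is generated by a single perfect complex \cite[Theorem A]{HR}. It is also generated by the representations $V$. Hence it is generated by a single representation $V_0$. All the $T_VF$ in question then lie in the thick subcategory generated by $T_{V_0}F$, which proves the claim.

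So $\Xi(\fs,\fs)$ is the set of irreducible representations of a finite quotient of $\cG$. As $\cG$ is connected, $\Xi(\fs,\fs)=\{1\}$. It follows that each $\Xi(\fs',\fs)$ is either empty or consists of one character $d(\fs',\fs)$. Nonemptiness is an equivalence relation on $\mathfrak S$, and $d$ is a $\mathsf W$-invariant cocycle on this relation.

If $\gamma\in\mathsf W$ and $\gamma\fs$ is equivalent to $\fs$, then $d(\gamma^n\fs,\fs)=n\,d(\gamma\fs,\fs)$. Since $X^*(\cG)$ is torsion-free, this forces $d(\gamma\fs,\fs)=0$. We can therefore find a $\mathsf W$-invariant $\chi$ with $d(\fs',\fs)=\chi(\fs')-\chi(\fs)$. By Lemma \ref{lem:nakayama}, it has the required property.
\end{proof}

\section{The constancy theorem}

We fix the categories $\cC_M$ of Proposition \ref{prop:cuspnormal}. The results of \S\S\ref{ss:zastava}--\ref{ss:walls} are stated for $G$, and apply equally to each of its Levi subgroups.

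\subsection{Zastava spaces}\label{ss:zastava}
Let $P,P^-$ be opposite parabolics with Levi $M$, and let $U^-$ be the unipotent radical of $P^-$. The functor $\CT_{P^-!}\Eis_P$ is given by the correspondence $\Bun_P\times_{\Bun_G}\Bun_{P^-}$. Let $Z$ be the open substack on which the two reductions are generically transverse. This is the open Zastava space of \cite[\S5]{HHS}. Restricting the correspondence to $Z$ defines an endofunctor $\mathcal Z$ of $\cD_M$.

\begin{lemma}\label{lem:zastava}
The functor $\mathcal Z$ preserves $\cC_M$.
\end{lemma}

\begin{proof}
We ignore the normalizing factors, which are shifted unramified twists. On $Z$, the determinant of $\mathrm{Lie}\,U_P\to\mathfrak g/\mathfrak p^-$ is a fiberwise nonzero section of a line bundle. Its divisor is the locus where the reductions fail to be transverse. This gives a map $Z\to\bigsqcup_d\Div^{(d)}$ to the spaces of effective divisors.

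Stratify $\Div^{(d)}$ by multiplicities. Each stratum has a finite \'etale cover by the open subset $S\subset(\Div^1_{E'})^r$ where the points have distinct images in $\Div^1$. Our coefficients are rational, so by excision it suffices to treat the pullback $Z_S$.

Away from the divisor, the two reductions define a reduction to $M$. By Beauville--Laszlo gluing, a point of $Z_S$ is an $M$-bundle together with a point of a twisted form of $\Gr_{U^-}\cap\Gr_P^{\nu_i}$ at each of the $r$ legs. Here $\nu_i\in\pi_1(M)$, and $\langle2\rho_P,\nu_i\rangle$ is determined by the multiplicity. The second $M$-bundle is given by the images of these points in $\Gr_M^{\nu_i}$.

Let $\mathcal K_\nu$ be the $!$-pushforward of the constant sheaf along $\Gr_{U^-}\cap\Gr^\nu_P\to\Gr^\nu_M$, viewed on the local Hecke stack of $M$. The correspondence $Z_S$ sends $B$ to a direct sum of objects
\[R\Gamma_c(S,T_{\mathcal K_{\nu_1}}\cdots T_{\mathcal K_{\nu_r}}B).\]
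By excision, $R\Gamma_c(S,-)$ is built from Weil--Deligne cohomology along partial diagonals. This is computed by a finite complex of inertia invariants, which are retracts of the underlying object. It is therefore enough to show that $\mathcal K_\nu$ lies in the thick subcategory generated by twists of Satake sheaves.

For this we approximate $\Gr_{U^-}$ by a Schubert cell, as in the proof of the Gindikin--Karpelevich formula in \cite{BFK}. Let $\lambda$ be a large multiple of a central cocharacter of $M$ which is positive on the roots of $U^-$. We claim that
\begin{equation}\label{eq:cell}
\Gr_{U^-}\cap\Gr_P^\nu=\xi^{-\lambda}\Gr_{G,\lambda}\cap\Gr_P^\nu.
\end{equation}
Granting this, $\mathcal K_\nu$ is a central translate of a component of the constant term of the extension by zero from $\Gr_{G,\lambda}$. We then conclude by (C).

We check \eqref{eq:cell} on geometric points. Let $v$ span the line $\det(\mathrm{Lie}\,U_P)\subset\bigwedge^{\dim U_P}\mathfrak g$. For $g\in\Gr_P^\nu$, the valuation of $g^{-1}v$ depends only on $\nu$. The orbit map of $v$ is finite on $U^-$, so the left side of \eqref{eq:cell} is bounded. It thus lies in the orbit of the base point under $\xi^{-\lambda}L^+U^-\xi^\lambda$ for large $\lambda$. This gives one inclusion.

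Conversely, suppose that $g=\xi^{-\lambda}h\xi^\lambda$ lies in $\Gr_P^\nu$, with $h\in L^+G$. Write $h^{-1}v=\sum_{j\geq0}v_j$, where the $\lambda$-weight of $v_j$ exceeds that of $v$ by $j$. Then $g^{-1}v=\sum_j\xi^{-j}v_j$. For large $\lambda$, the bound on the valuation forces $v_j\equiv0$ modulo $\xi$ for all $j>0$. So $h$ reduces into $P$, and $h\in L^+U^-\cdot L^+P$. Since $\xi^{-\lambda}L^+P\xi^\lambda\subset L^+G$, the point $g$ lies in $\Gr_{U^-}$.
\end{proof}

Fix a faithful representation $V$ of $G$. From now on, $(\ ,\ )$ and $|\cdot|$ denote its trace form on cocharacters and the associated norm. This form is positive definite.

\begin{lemma}\label{lem:transverse}
Let $\mathcal E$ be a $G$-bundle over a geometric point, with Newton point $\nu$. Suppose that $\mathcal E$ has a $P$-reduction whose $M$-bundle is semistable, with Newton point $\mu$. Then $|\nu|\leq|\mu|$. Suppose further that
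\[\langle\alpha,\mu\rangle>|\alpha|\sqrt{|\mu|^2-|\nu|^2}\]
for every root $\alpha$ of $U_P$. Then $\mathcal E$ comes from some $b\in B(M)$ with $\nu_b$ positive on the roots of $U_P$, and the unique $P^-$-reduction of $\mathcal E$ of type $b$ is generically transverse to the given $P$-reduction.
\end{lemma}

\begin{proof}
Over an algebraic closure of the function field, choose a maximal torus contained in both the given parabolic and the Harder--Narasimhan parabolic. We regard $\mu$ and $\nu$ as rational cocharacters of this torus.

The $P$-reduction gives a filtration of $V_{\mathcal E}$ with semistable graded pieces. Let $V_{\mathcal E}^{\geq s}$ be a step of the Harder--Narasimhan filtration. Its graded pieces for the first filtration are subsheaves of semistable bundles. Hence
\[-\sum\langle\lambda,\nu\rangle=\deg V_{\mathcal E}^{\geq s}\leq-\sum\langle\lambda,\mu\rangle,\]
where both sums run over the weights $\lambda$ of $V$ with $-\langle\lambda,\nu\rangle\geq s$. Equality holds for $s\ll0$. Integrating over $s$ gives $|\nu|^2\leq(\mu,\nu)$, and therefore
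\[|\mu-\nu|^2\leq|\mu|^2-|\nu|^2.\]
This proves the first claim. Under the further hypothesis, $\nu$ is positive on every root of the unipotent radical of the given parabolic. So the Harder--Narasimhan parabolic lies in the opposite parabolic through our torus. Coarsening the Harder--Narasimhan reduction accordingly gives the desired $P^-$-reduction.
\end{proof}

\subsection{Moving away from the walls}\label{ss:walls}

\begin{proposition}\label{prop:eis}
Let $P,Q$ be parabolics with Levi subgroups $M,L$. If $A\in\cC_M$ is compact and $B\in\cC_L$, then $\uHom(\Eis_PA,\Eis_QB)$ is constant.
\end{proposition}

\begin{proof}
If $P=G$ or $Q=G$, this follows from Lemma \ref{lem:cusp}. Otherwise, we may assume by Weyl invariance that $P$ is standard. We may also assume that $B$ is compact, and that $A$ and $B$ are each supported on one component. Let $\lambda$ and $\mu$ be their slopes, and put $F=\Eis_QB$. Suppose that $\uHom(\Eis_PA,F)$ is not constant.

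By (D1) this object equals $\uHom(A,\CT_{P^-!}F)$. So one of the finitely many bundles $\mathcal E$ in the support of $F$ has a $P^-$-reduction of slope $\lambda$, and then $\mathrm{ad}\,\mathcal E$ has a subbundle of degree $\langle2\rho_P,\lambda\rangle$. This integer is therefore bounded above in terms of $F$. Keeping $F$ fixed, we choose the counterexample $A$ so that $\langle2\rho_P,\lambda\rangle$ is maximal.

Let $\eta$ be a cocharacter of the split center of $M$ which is positive on the roots of $U_P$. Let $V_n$ be the irreducible representation of $\widehat G$ with highest weight $n\eta$. Put $A_n=T_{n\eta}A\in\cC_M$, where $n\eta$ is viewed as a character of $\widehat M$.

By Lemma \ref{lem:filtration}, $T_{V_n^\vee}\Eis_PA_n$ has a finite filtration in which one graded piece is a shift of $\Eis_PA$. The other pieces are of the form $\Eis_PA'$, with $A'\in\cC_M$ compact and of strictly larger $\langle2\rho_P,-\rangle$. By maximality,
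\[\uHom(T_{V_n^\vee}\Eis_PA_n,F)=\uHom(\Eis_PA_n,T_{V_n}F)\]
is not constant. Now apply Lemma \ref{lem:filtration} to $T_{V_n}F$. Its graded pieces are of the form $\Eis_QB'$, where $B'\in\cC_L$ has a slope $\mu'$ with $\mu'^+\leq\mu^++n\eta$. So the next claim gives a contradiction.

\begin{claim}
Let $n$ be sufficiently large. Let $Q'$ be any parabolic, with Levi $L'$, and let $B'\in\cC_{L'}$ be supported on one component, of slope $\mu'$ with $\mu'^+\leq\mu^++n\eta$. Then $h(\Eis_{Q'}B')$ is constant, where $h=\uHom(\Eis_PA_n,-)$.
\end{claim}

Let $b\in B(M)$ be the support of $A_n$. For large $n$, its Newton point $\lambda+n\eta$ is positive on the roots of $U_P$. So by (D2), $h$ depends only on the stalk at $b$. By (D4) and Weyl invariance, we may assume that $\mu'$ is dominant and
\[\lambda+n\eta\leq\mu'\leq\mu^++n\eta.\]
Then $\mu'-n\eta$ is bounded independently of $n$. Every root of $U_P$ thus takes a value at least $n-O(1)$ on $\mu'$. In particular $L'\subset M$. There are finitely many possible $\mu'$, and we argue by induction on $|\mu'|$.

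\emph{The parabolic $Q_0=(Q'\cap M)U_{P^-}$.} Put $F'=\Eis_{Q'\cap M}B'\in\cD_M$, so that $\Eis_{Q_0}B'=\Eis_{P^-}F'$. By (D4), the Newton points in the support of $F'$ lie in the convex hull of the orbit of $\mu'$ under the Weyl group of $M$. They are therefore positive on the roots of $U_P$. Elements of $B(M)$ with this property are determined by their images in $B(G)$. By (D2), the stalk of $\Eis_{P^-}F'$ at $b$ is the stalk of $F'$ at $b$, up to a shift and an unramified twist. If $L'\neq M$, the cuspidal parts of this stalk vanish. If $L'=M$, then $F'=B'\in\cC_M$. In both cases $h(\Eis_{Q_0}B')$ is constant.

\emph{Crossing a wall.} As in the proof of \cite[Theorem 3.1.2]{HHS}, we connect $Q_0$ to $Q'$ by a minimal chain of adjacent parabolics with Levi $L'$. All of them have the same intersection with $M$. Two adjacent members lie in a parabolic $\tilde Q$ with Levi $N$, and meet $N$ in opposite maximal parabolics $R^\pm$. The roots of $U_{R^+}$ do not lie in $M$. So we can choose the signs so that these roots take values at least $n-O(1)$ on $\mu'$.

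Let $b'$ be the support of $B'$. By (D2), there is a map $\Eis_{R^+}B'\to\Eis_{R^-}B'$ on $\Bun_N$ whose fiber is a finite extension of the sheaves
\[C_{b''}=i_{b''!}i_{b''}^*\Eis_{R^+}B',\qquad b''\prec b'\text{ in }B(N).\]
It is enough to show that each $h(\Eis_{\tilde Q}C_{b''})$ is constant.

By (D4), this object vanishes unless $\nu_{b''}^+\geq\lambda+n\eta$. In the remaining case,
\[|\mu'|^2-|\nu_{b''}|^2\leq|\mu^++n\eta|^2-|\lambda+n\eta|^2=O(n).\]
So for large $n$, Lemma \ref{lem:transverse} applies to $R^+\subset N$. If $C_{b''}\neq0$, it shows that $b''$ comes from an element of $B(L')$, also denoted $b''$, whose Newton point is positive on the roots of $U_{R^+}$. It also shows that the fiber of $\Bun_{R^+}\times_{\Bun_N}\Bun_{R^-}$ over $(b',b'')$ lies in the Zastava space. By (D2), up to a shift and an unramified twist,
\[C_{b''}\cong\Eis_{R^-}B'',\qquad B''=i^{L'}_{b''!}\,i^{L'*}_{b''}\mathcal Z(B').\]
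By Lemma \ref{lem:zastava} we have $B''\in\cC_{L'}$. If $B''\ne0$, then $b''$ is basic in $L'$ and $B''$ has slope $\nu_{b''}$. This slope satisfies $\nu_{b''}^+\leq\mu'$ and $|\nu_{b''}|<|\mu'|$. By transitivity and the induction hypothesis, $h(\Eis_{\tilde Q}\Eis_{R^-}B'')$ is constant. This proves the claim and the proposition.
\end{proof}

\subsection{Proof of the theorem for quasisplit groups}
For each $M$, let $\cD_M^\circ\subset\cD_M$ be the localizing subcategory generated by the Eisenstein series of objects of $\cC_L$, for all $L\subseteq M$ and all parabolics of $M$ with Levi $L$. These categories are preserved by Eisenstein functors. They are preserved by Hecke operators, by Lemma \ref{lem:filtration}. They are also stable under unramified twists and under twists by characters of $G^{\mathrm{ab}}(E)$. By Proposition \ref{prop:eis}, $\uHom(Y,F)$ is constant for $Y,F\in\cD^\circ_M$ with $Y$ compact.

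It remains to show that $\cD_M^\circ=\cD_M^\chi$ for a good normalization $\chi$. By induction we may assume this for proper Levi subgroups, and take $M=G$. By adjunction and Lemma \ref{lem:good}, $\CT_{P*}$ then maps $\cD_G^\circ$ to $\cD_M^\circ$ for every proper parabolic $P$ with Levi $M$. For each block $\fs$, we will find $\chi(\fs)$ such that
\begin{equation}\label{eq:both}
i_{b!}D_\fs\langle\chi(\fs)\rangle\subset\cD_G^\circ\quad\text{and}\quad i_{b\sharp}D_\fs\langle\chi(\fs)\rangle\subset\cD_G^\circ.
\end{equation}

Suppose first that $b$ is not basic. Then $b$ comes from a basic element of the centralizer $M$ of $\nu_b$, with $M_b=G_b$. We give $\fs$ the value of $\chi$ that it has as a block of $\Bun_M$. Then \eqref{eq:both} follows from (D2). It also follows from (D2) that $i_{b!}i_b^*$ preserves $\cD_G^\circ$. By excision, if $F\in\cD_G^\circ$ is compact, then the extensions by zero of its basic stalks lie in $\cD_G^\circ$ as well.

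Now let $b$ be basic, so that $i_{b!}=i_{b\sharp}$. If $\fs$ is not supercuspidal, then it has a projective generator which is parabolically induced from a block of a proper Levi subgroup. In this case \eqref{eq:both} follows from (D3).

If $\fs$ is supercuspidal, consider the category of $Y\in D_\fs\otimes\cR$ with $i_{b!}Y\in\cD_G^\circ$. We claim that it contains a nonzero compact object. For cuspidal $\fs$ this is clear. Otherwise, some proper Eisenstein series has nonzero $\fs$-part. Since $\cD^\circ_M$ generates $\cD_M$ over $\cR$, we can take this Eisenstein series to be a compact object of $\cD_G^\circ$. Its $\fs$-part is then the object we want. Now Lemma \ref{lem:block}.(2) gives \eqref{eq:both}.

The first inclusion in \eqref{eq:both} gives $\cD_G^\chi\subset\cD_G^\circ$. The second shows that $\uHom(i_{b\sharp}\Pi_\fs\langle\chi(\fs)\rangle,F)$ is constant for all $F\in\cD_G^\circ$, so $\cD_G^\circ\subset\cD_G^\chi$. Hence the two categories agree and $\chi$ is good. This proves Theorem \ref{thm:constant} for quasisplit $G$. The resulting normalizations are invariant under twisting by characters of $G^{\mathrm{ab}}(E)$.

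\subsection{Fixing the center}\label{ss:center}
We remove the quasisplit hypothesis by the reductions used in \cite[\S3]{HHS}. If $G$ has connected center, then it becomes quasisplit after twisting by an element of the minimal Levi subgroup which is basic in $G$. Such a twist identifies the stacks $\Bun_M$ and $\Bun_P$ and the Hecke operators on the two sides. So the theorem holds for $G$, again with twist-invariant normalizations.

In general, choose an exact sequence $1\to G\to\tilde G\to D\to1$, where $D$ is a torus and $\tilde G$ has connected center. Consider the map
\[f:\Bun_G=\Bun_{\tilde G}\times_{\Bun_D}\ast\to\Bun_{\tilde G}.\]
By Clifford theory, the blocks of $\tilde G_b(E)$ lying over a given block $\fs$ of $G_b(E)$ form one orbit under the characters of $D(E)$. So they all have the same value of $\chi$, and we define $\chi(\fs)$ to be this value. We do the same for the Levi subgroups.

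Then $f^*$ maps $\cD_{\tilde G}^\chi$ into $\cD_G^\chi$. The image generates, because $\cInd_{K\cap G_b(E)}^{G_b(E)}\bQ$ is a summand of the restriction of $\cInd_K^{\tilde G_b(E)}\bQ$. The charts $\mathcal M_b$, the stacks $\Bun_P$ and the Hecke stacks for $G$ are open and closed in the base changes along $\ast\to\Bun_D$ of those for $\tilde G$. So $f^*$ is compatible with the functors $i_{b\sharp}$, with $\Eis_P$, and with $T_V$ for representations $V$ of $\widehat G$. Hence $\chi$ is good and has the required stability. This completes the proof of Theorem \ref{thm:constant}.

\section{Applications}

\subsection{The integral category}\label{ss:gluing}

\begin{lemma}\label{lem:fracture}
Base change identifies $\bZ$-linear presentable stable $\infty$-categories with triples consisting of a $\bQ$-linear category $\cC_1$, a $\widehat\bZ$-linear category $\cC_2$, and an equivalence between their base changes to $\bA$. This is compatible with tensor products, colimit-preserving linear functors, and natural transformations.
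\end{lemma}

\begin{proof}
This is the usual formal gluing. Write $\cC_{12}$ for the common base change. The right adjoint of base change sends a triple to $\cC_1\times_{\cC_{12}}\cC_2$. The ring $\widehat\bZ$ is torsion-free, and $\bZ/n=\widehat\bZ/n$ for all $n\geq1$. So the unit and counit of the adjunction are equivalences on torsion objects. They are also equivalences on rational objects.

Both functors have colimit-preserving right adjoints. For the unit, the right adjoint is a fiber product of restrictions of scalars. For the counit, it is induced by $X\mapsto(X_1,X\times_{X\otimes\mathbb Q}(X_1\otimes\bA))$, where $X_1\in\cC_1$ is the restriction of scalars of $X\otimes\mathbb Q$. Every object is an extension of a rational object by a torsion one, so both functors are equivalences.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose normalizations as in Theorem \ref{thm:constant}. By Lemma \ref{lem:good} and Proposition \ref{prop:family},
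\[\cD_G^\chi\otimes_{\bQ}\bA\cong\cD_G\otimes_{\cR}D(\bA)\cong D(\Bun_G,\widehat\bZ)\otimes_{\widehat\bZ}\bA.\]
We define $D(\Bun_G,\bZ)$ by gluing $\cD^\chi_G$ and $D(\Bun_G,\widehat\bZ)$ along this equivalence. Base change along $\widehat\bZ\to\Zl$ gives the equivalences in (3).

We identify $D(G_b(E))$ with the product of the categories $D_\fs\langle\chi(\fs)\rangle$, by twisting each block. The functor $a^*$ forgets the action of $\cG$, so over $\bA$ this identification becomes the identity. Hence the strata glue to $D(G_b(E),\bZ)$. The functors $i_{b\sharp}$, $i_b^*$ and $i_{b!}$ respect $\cD_G^\chi$, so they glue, together with their adjunctions and excision triangles. The objects $i_{b\sharp}\cInd_K^{G_b(E)}\bZ$, for $K$ open and pro-$p$, are then compact generators.

The category $\cD_G^\chi\otimes\cW^{\otimes I}$ is the full subcategory of $\cD_G\otimes\cW^{\otimes I}$ consisting of objects whose underlying sheaf lies in $\cD_G^\chi$. So the Hecke action restricts to $\cD^\chi_G$ with all of its structure, and it glues. The same holds for $\Eis_P$.

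Finally, $i_b^*$, $i_{b!}$ and $\Eis_P$ have colimit-preserving linear right adjoints over $\bQ$ and over $\widehat\bZ$, since they preserve compact objects there. These adjoints commute with base change. So $i_{b*}$, $i_b^!$ and $\CT_{P*}$ glue as well.
\end{proof}

\subsection{Cohomology of moduli of shtukas}\label{ss:shtukas}

\begin{proof}[Proof of Theorem \ref{thm:shtukas}]
Let $K$ be pro-$p$. By \cite[\S IX.3]{FS}, the complex $R\Gamma_c(\Sht_K,\Lambda)$ agrees with $i_b^*T_Vi_{1!}\cInd_K^{G(E)}\Lambda$, where $V$ is the representation attached to $\mu$. This holds functorially in $\cInd_K^{G(E)}\Lambda$, up to a shift and a twist which are defined over $\bZ$. We use the same formula to define $\mathcal K_K$ over $\bZ$, and put $\mathcal K=\colim_K\mathcal K_K$. Part (1) follows from Theorem \ref{thm:main} and the flatness of $\Zl$ over $\bZ$.

For (2), we may assume that $K$ is pro-$p$. Indeed, if $K'\subset K$ is open and $\ell\nmid[K:K']$, then the cohomology at level $K$ is a summand of that at level $K'$.

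The object $\mathcal K_K\in D(G_b(E),\bZ)$ is compact. It therefore descends to a compact object $\mathcal K'$ over $\mathcal O_L[1/p]$, for some number field $L$. The category of smooth representations of $G_b(E)$ over this ring is locally noetherian \cite{DHKM}. So each $H^i(\mathcal K')$ is finitely generated, and so is its torsion subrepresentation. Hence there is a single integer $n\geq1$ which kills the torsion in all degrees.

For $\ell\nmid np$, the module
\[H^i_c(\Sht_K,\mathbb Z_\ell)\otimes_{\mathbb Z_\ell}\Zl\cong H^i(\mathcal K')\otimes_{\mathcal O_L[1/p]}\Zl\]
is then flat over $\Zl$. So $H^i_c(\Sht_K,\mathbb Z_\ell)$ is torsion-free.

For (3), the complex $R\Hom_{G_b(E)}(\mathcal K_K,\rho)$ is perfect over $\bZ$, because $\mathcal K_K$ is compact and $\rho$ is admissible. Its formation commutes with base change. After inverting a suitable integer, it is a direct sum of shifts of free modules. The claim follows.
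\end{proof}

\end{document}
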